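\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bs}{\backslash}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\Hy}{\mathbf H}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Spin}{Spin}

\newenvironment{pf}{\begin{proof}}{\end{proof}}

\title{On hyperbolic manifolds with one end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that for all $n \geq 4$ and $k \geq 1$, the finite volume hyperbolic $n$-manifolds with exactly $k$ cusps fall into infinitely many commensurability classes. In particular, one-cusped hyperbolic manifolds exist in every dimension, and Stover's finiteness theorem for arithmetic orbifolds with a given number of ends does not extend even to quasi-arithmetic manifolds. We also make his dimension bound sharp: one-cusped arithmetic hyperbolic $n$-orbifolds exist if and only if $n \leq 11$, and each of these dimensions has a manifold example.
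\end{abstract}


\section{Introduction}\label{sec:intro}

Let $\Hy^n$ be real hyperbolic $n$-space and $\Gam$ a nonuniform lattice in its isometry group. The orbifold $\Gam \bs \Hy^n$ has finitely many ends, or cusps, and we write $e(\Gam)$ for their number. Stover \cite{Stover} proved that the arithmetic $\Gam$ with a given value of $e(\Gam)$ lie in finitely many commensurability classes, even when $n$ varies, and that $e(\Gam) > 1$ for arithmetic $\Gam$ once $n \geq 30$. We find the exact dimension at which one-cusped arithmetic examples stop, and we show that without arithmeticity they never do.

For a rational quadratic form $q$ of signature $(n,1)$, let $\SO^+(q,\Q)$ be the group of rational isometries of $q$ that have determinant one and preserve each sheet of the hyperboloid. It acts on $\Hy^n$, and lattices contained in it are quasi-arithmetic. Our main result is the following.

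\begin{thm}\label{thm:main}
Let $n \geq 4$ and $k \geq 1$, and let $q$ be any rational quadratic form of signature $(n,1)$. Then $\SO^+(q,\Q)$ contains a torsion-free lattice $\Gam$ such that $\Gam \bs \Hy^n$ has exactly $k$ cusps, each with a torus as cross-section.
\end{thm}

One-cusped manifolds are classical in dimensions $2$ and $3$. Their existence in higher dimensions came up in work of Long and Reid \cite{LR}, and Kolpakov and Martelli \cite{KM} settled dimension $4$. Deraux and Stover \cite[\S1.1]{DS} record that no example was known in any greater dimension, and raise the possibility that high dimensions have none. For orbifolds, there are arithmetic examples for $n \leq 9$ \cite{Hild} and $n = 10, 11$ \cite{Stover}, and infinitely many commensurability classes for $n = 4$ \cite{GMZZ}. Varying $q$ in Theorem \ref{thm:main} gives the following.

\begin{cor}\label{cor:main}
For all $n \geq 4$ and $k \geq 1$, there are infinitely many commensurability classes of orientable finite volume hyperbolic $n$-manifolds with exactly $k$ cusps.
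\end{cor}

The manifolds are made by cutting an arithmetic manifold along disjoint totally geodesic hypersurfaces and regluing the pieces. Such gluings go back to Gromov and Piatetski-Shapiro \cite{GPS}; see \cite{Agol, Mila} for versions with commensurable pieces and \cite{KM, Slavich} for the joining of cusps in dimension $4$. A cusp missed by the hypersurfaces survives any regluing, so the first task is to find a finite cover in which disjoint hypersurfaces meet \emph{every} cusp. This is done in \S\ref{sec:walls}, after preparations in \S\ref{sec:arithmetic} and \S\ref{sec:sparse}. In \S\ref{sec:reglue} we make enough of the hypersurfaces isometric to one another, and reduce the count of cusps to a count of boundary circles of a ribbon graph. The covering arguments rest on the work of Wise and his collaborators.

The construction can sometimes be carried out inside an arithmetic group. Together with a class number bound proved in \S\ref{sec:bound}, this gives the sharp form of \cite[Thm.~1.3]{Stover}. The proofs are completed in \S\ref{sec:onecusp}.

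\begin{thm}\label{thm:arith}
For $n \geq 2$ the following are equivalent.
\begin{enumerate}
\item There is a one-cusped arithmetic hyperbolic $n$-orbifold.
\item There is a one-cusped orientable arithmetic hyperbolic $n$-manifold.
\item $n \leq 11$.
\end{enumerate}
\end{thm}


\section{Arithmetic lattices and their walls}\label{sec:arithmetic}

Assume $n \geq 4$. Let $q$ be a form of signature $(n,1)$ on $V = \Q^{n+1}$, with bilinear form $(\ ,\ )$. By Meyer's theorem $V$ is the orthogonal sum of a hyperbolic plane and a positive definite space $W$. The set $\mc C$ of \emph{cusp points} consists of the isotropic lines in $V$, viewed in $\partial \Hy^n$. Up to conjugacy, each nonuniform arithmetic lattice is commensurable with the integral orthogonal group of such a $q$, and its cusps are its orbits on $\mc C$.

If an isometry conjugates a Zariski dense subgroup of $\SO(q,\Q)$ into $\SO(q',\Q)$, then it is a real multiple of a rational similarity from $q$ to $q'$. Indeed, the intertwiners between the two absolutely irreducible rational representations form a line defined over $\Q$.

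\subsection{Walls}\label{subsec:walls}

A \emph{wall} is a hyperplane $v^\perp \subset \Hy^n$ with $v \in V$ and $q(v) > 0$. It \emph{passes through} the cusp points in its ideal boundary. For a family $\mc A$ of walls, $C(\mc A)$ is the set of cusp points through which some member passes. Two distinct walls \emph{cross} if they meet in $\Hy^n$, and a family is \emph{disjoint} if no two members cross.

Fix an arithmetic lattice $\Delta < \SO^+(q,\Q)$, preserving an integral lattice $\mc L \subset V$. Fix also a union $\mc W$ of finitely many $\Delta$-orbits of walls with $C(\mc W) = \mc C$. The family $\mc W$ is locally finite, and its walls have normal vectors in $\mc L$ of norm at most some $d$. Since inner products in $\mc L$ are integers, there is a $\Delta$-invariant family of disjoint horoballs $B_x$, $x \in \mc C$, such that a wall of $\mc W$ meets $B_x$ only if it passes through $x$.

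For $x \in \mc C$, take the upper half-space model in which $x = \infty$ and $B_x$ is bounded by the plane at height $1$. Let $d_x$ be the Euclidean metric on $\partial \Hy^n \smallsetminus \{x\}$ in this model. Walls of $\mc W$ through $x$ are vertical, and the others are hemispheres of radius less than $1$. For $y \in \mc C \smallsetminus \{x\}$ and an ideal point $z \neq x, y$, inversion at $y$ shows that
\begin{equation}\label{eq:inversion}
d_x(y,z)\, d_y(x,z) = \text{(Euclidean diameter of $B_y$)} \leq 1.
\end{equation}

In the rest of this section and in \S\S\ref{sec:sparse}--\ref{sec:reglue}, $\Gam$ denotes a finite index subgroup of the principal congruence subgroup of $\Delta$ of some fixed level greater than $2d$. Subscripts denote stabilizers. We use the following facts.
\begin{itemize}
\item[(W1)] $\Gam$ is torsion-free and each $\Gam_x$ is a lattice of translations. We write such lattices additively.
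\item[(W2)] Each $\Gam$-orbit in $\mc W$ is disjoint. It has an invariant coorientation, in which all its walls through a given cusp point face the same way.
\item[(W3)] Modulo $\Gam$ there are finitely many cusp points, incident pairs $(x,w)$, crossing pairs of walls, crossing pairs together with a common cusp point, and parallel pairs through a cusp point $x$ at bounded $d_x$-distance. Here all walls are in $\mc W$.
\item[(W4)] $\Gam_w$ acts on $w$ as a lattice. If $\al$ and $\beta$ cross, then $\Gam_\al \cap \Gam_\beta$ acts on $\al \cap \beta$ as a lattice, so it is infinite.
\end{itemize}
Here (W1) is Minkowski's lemma, and (W2) holds because the congruence condition excludes $-(v,v) \leq (v, \gam v) < (v,v)$. Statement (W3) follows from local finiteness and compactness of the complement of the cusps, and (W4) is the Borel--Harish-Chandra theorem.

\subsection{Separability and Dehn filling}

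The group $\Gam$ is hyperbolic relative to its cusp subgroups. Its relatively quasiconvex subgroups are its geometrically finite subgroups, and this class is closed under finite intersections \cite{Hruska}. We quote three groups of results.

\begin{thm}\label{thm:sep}
Any finite product of geometrically finite subgroups of $\Gam$ is closed in the profinite topology.
\end{thm}

For a single subgroup this is due to Bergeron, Haglund, and Wise \cite{BHW}. The general case then follows from Minasyan and Mineh \cite[Thm.~1.8]{MM}.

\begin{thm}\label{thm:fill}
Let $G$ be finitely generated and hyperbolic relative to $P_1, \dots, P_r$.
\begin{enumerate}
\item There is a finite set $F \subset G \smallsetminus \{1\}$ such that, if normal subgroups $N_i \lhd P_i$ miss $F$, then each $P_i/N_i$ embeds in $G / \langle\!\langle N_1, \dots, N_r \rangle\!\rangle$, and this quotient is hyperbolic relative to the $P_i / N_i$.
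\item If $G = \Gam$ and the $P_i$ are the cusp subgroups, there are finite index subgroups $\dot P_i < P_i$ such that this quotient is hyperbolic and virtually compact special whenever each $N_i$ has finite index in $\dot P_i$.
\item If $G$ is hyperbolic and virtually compact special, then it is residually finite, and there are finite index subgroups $\dot P_i < P_i$ with the following property. For any finite index normal subgroups $P_i' \lhd P_i$ contained in $\dot P_i$, some finite index $G' \lhd G$ has $G' \cap P_i = P_i'$ for all $i$.
\end{enumerate}
\end{thm}

Part 1 is \cite[Thm.~1.1]{Osin}. Part 2 is \cite[Thm.~15.6]{Wise}, which applies because $\Gam$ is virtually sparse special; see \cite{BHW, BW} and \cite[Thm.~7.4]{PS}. Part 3 is the form of Wise's malnormal special quotient theorem \cite[Thm.~12.2]{Wise} given in \cite[Thm.~1.4]{Shepherd}.

\begin{thm}\label{thm:rel}
Let $\mc P$ be a finite almost malnormal collection of geometrically finite subgroups of $\Gam$, such that each cusp subgroup is conjugate into one of them. Call a subgroup \emph{$\mc P$-parabolic} if it is conjugate into a member of $\mc P$.
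\begin{enumerate}
\item $\Gam$ is hyperbolic relative to $\mc P$. A subgroup is geometrically finite if and only if it is quasiconvex relative to $\mc P$ and meets every conjugate of a member of $\mc P$ in a geometrically finite subgroup.
\item Let $H$ be quasiconvex relative to $\mc P$, and let $P$ be conjugate to a member of $\mc P$. There is a finite set $F \subset P \smallsetminus H$ such that, if $H \cap P < P' < P$ and $P'$ misses $F$, then $\langle H, P' \rangle = H *_{H \cap P} P'$. This group is quasiconvex relative to $\mc P$, and each of its $\mc P$-parabolic subgroups is conjugate within it into $H$ or $P'$.
\end{enumerate}
\end{thm}

Part 1 is due to Yang \cite[Thms.~1.1, 1.3]{Yang} and part 2 to Mart\'inez-Pedroza \cite[Thm.~1.1]{MP}.


\section{Cusps of arithmetic orbifolds}\label{sec:bound}

Stover bounds $e(\Gam)$ below by a class number divided by the index of a principal arithmetic subgroup. We avoid the division by attaching to each cusp an invariant that no isometry can change.

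\begin{prop}\label{prop:spinor}
Let $\Gam$ be any nonuniform arithmetic lattice in the isometry group of $\Hy^n$, $n \geq 4$. There is a positive definite $\Z$-lattice $\Lam$ of rank $n-1$ such that $e(\Gam)$ is at least the number of isometry classes in the spinor genus of $\Lam$.
\end{prop}

\begin{pf}
Elements of $\Gam$ are multiples of rational similarities of $q$, so the adjoint action of $\Gam$ preserves the rational Lie algebra $\mf g$ of $\SO(q)$. A finite index subgroup preserves a $\Z$-lattice in $\mf g$, hence $\Gam$ preserves one, say $\mf L$. For $x \in \mc C$, let $\mf n_x \subset \mf g$ be the Lie algebra of the translations fixing $x$. It has a Euclidean metric defined up to scale. The similarity class of the lattice $\Lam_x = \mf L \cap \mf n_x$ depends only on the orbit $\Gam x$.

Let $x_0$ be an isotropic line orthogonal to $W$. Identify $\mf n_{x_0}$ with $W$ as a $\Spin(W)$-module and set $\Lam = \Lam_{x_0}$. Every class in the spinor genus of $\Lam$ is represented by $m \Lam$ for some finite adelic point $m$ of $\Spin(W) \subset \Spin(q)$. The stabilizer of $\mf L$ in the finite adelic points of $\Spin(q)$ is open. So strong approximation \cite[Thm.~7.12]{PR} gives $g \in \Spin(q)(\Q)$ with $g \mf L = m \mf L$. Then
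\[
g \Lam_{g^{-1} x_0} = g \mf L \cap \mf n_{x_0} = m \mf L \cap \mf n_{x_0} = m \Lam.
\]
Thus each $m \Lam$ is similar to some $\Lam_x$. The lattices $m \Lam$ all have the same determinant, so two of them are similar only if they are isometric.
\end{pf}

\begin{cor}\label{cor:twelve}
A noncompact arithmetic hyperbolic $n$-orbifold with $n \geq 12$ has at least two cusps.
\end{cor}

\begin{pf}
A positive definite lattice of rank at least $5$ that is alone in its spinor genus is alone in its genus \cite{EH}. Such a lattice has rank at most $10$ \cite{Watson}.
\end{pf}


\section{Sparse families}\label{sec:sparse}

We return to the notation of \S\ref{subsec:walls}. A $\Gam$-invariant disjoint family $\mc A \subset \mc W$ is \emph{sparse} if distinct walls of $\mc A$ through a cusp point $x$ are always at $d_x$-distance at least $20$. Fix such a family. Its \emph{incidence graph} $\mc T$ has vertex set $\mc A \sqcup \mc C$, with an edge from $w$ to $x$ when $w$ passes through $x$. For a component $T$ of $\mc T$, let $G_T < \Gam$ be its stabilizer and $|T| \subset \Hy^n$ the union of its walls and of the horoballs at its cusp points. By (W3), $G_T \bs T$ is finite.

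\begin{lem}\label{lem:forest}
Let $x, \al, y, \dots, \al'$ be a path without backtracking in $\mc T$, starting at a cusp point and ending at a wall. Every ideal point $z$ of $\al'$ satisfies $z \neq x$ and $d_x(y,z) \leq 1$. In particular, $\mc T$ is a forest.
\end{lem}

\begin{pf}
We may assume $z \neq y$. Let $\al_1$ follow $y$ on the path. If the path ends there, then $d_y(x,z) \geq 20$. Otherwise let $y_1$ follow $\al_1$. Then $d_y(x,y_1) \geq 20$, and $d_y(y_1,z) \leq 1$ by induction on the length. In both cases $d_y(x,z) \geq 19$, so $z \neq x$ and \eqref{eq:inversion} applies. A cycle would give such a path with $\al'$ passing through $x$.
\end{pf}

Suppose that a cusp point $x$ lies between two walls in a component, and that $z, z' \neq x$ are ideal points of those walls. By the lemma:
\begin{itemize}
\item[$(*)$] $z$ and $z'$ are at least $18$ apart in the direction normal to the walls of $\mc A$ through $x$. Hence the geodesic $zz'$ enters $B_x$ to depth at least $\log 9 > 2$.
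\end{itemize}

\begin{lem}\label{lem:peripheral}
Each $G_T$ is geometrically finite and has infinite index in $\Gam$. If $T \neq T'$, then $G_T \cap G_{T'} = 1$. Hence Theorem \ref{thm:rel} applies to the collection $\mc P$ of groups $G_T$, one for each $\Gam$-orbit of components.
\end{lem}

\begin{pf}
The first sentence is clear if $T$ is a single cusp point. Otherwise, let $\al_0, x_1, \al_1, \dots, x_l, \al_l$ be an embedded path in $T$, and let $z, z' \notin \mc C$ be ideal points of $\al_0$ and $\al_l$. By $(*)$ the geodesic $zz'$ contains points $p_i \in B_{x_i}$. Triangles in $\Hy^n$ are $1$-thin, so $[p_i, p_{i+1}]$ lies within $2$ of $B_{x_i} \cup \al_i \cup B_{x_{i+1}}$. Likewise the rays from $p_1$ to $z$ and from $p_l$ to $z'$ lie within $1$ of $|T|$. Passing to limits, every geodesic with both ends in the limit set of $G_T$ lies within $2$ of $|T|$.

The convex hull of the limit set therefore lies in a bounded neighborhood of $|T|$. Such neighborhoods have finite volume modulo $G_T$, so $G_T$ is geometrically finite \cite{Bowditch}. For $x \in T$, Lemma \ref{lem:forest} puts the limit set within $d_x$-distance $1$ of the walls through $x$. So the limit set is not the whole sphere, and $G_T$ has infinite index.

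Let $1 \neq \gam \in G_T \cap G_{T'}$. Suppose that $\gam$ translates along a line in the tree $T$, and let $x$ be a cusp point on that line. By Lemma \ref{lem:forest}, the limits of $\gam^j x$ as $j \to \pm \infty$ lie within $d_x$-distance $1$ of the two cusp points next to $x$ on the line. So $\gam$ is loxodromic, and its axis enters $B_x$ to depth more than $2$. The axis lies within $2$ of $|T'|$, so $|T'|$ meets $B_x$. Thus $x \in T'$ and $T = T'$.

By symmetry, we may now assume that $\gam$ fixes a vertex in each of $T$ and $T'$. If $\gam$ is parabolic, its fixed point is a vertex of both. If it is loxodromic, both fixed vertices are walls containing its axis, so they coincide.
\end{pf}

For $\beta \in \mc W$, let $S(\beta) \subset \mc T$ be the subgraph spanned by the walls of $\mc A$ that cross $\beta$, together with the cusp points that $\beta$ shares with those walls. By (W3), $\Gam_\beta \bs S(\beta)$ is finite.

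\begin{lem}\label{lem:subtree}
The intersection of $S(\beta)$ with a component $T$ is empty or connected.
\end{lem}

\begin{pf}
Each cusp point of $S(\beta)$ is adjacent to a wall of $S(\beta)$. So let $\al, \al' \in T$ cross $\beta$. Choose ideal points $z, z' \notin \mc C$ of $\al \cap \beta$ and $\al' \cap \beta$, and let $x$ be a cusp point between $\al$ and $\al'$. The geodesic $zz'$ lies in $\beta$. By $(*)$, $\beta$ passes through $x$ and is not parallel to the walls of $\mc A$ there, so it crosses all of them. Thus the path from $\al$ to $\al'$ lies in $S(\beta)$.
\end{pf}

We can now prescribe the stabilizers of cusp points and walls in a finite cover. A family of subgroups $L_x$ is \emph{equivariant} if $\gam L_x \gam^{-1} = L_{\gam x}$ for $\gam \in \Gam$, and likewise for walls. In computing the girth of a graph, a double edge counts as a cycle of length $2$.

\begin{prop}\label{prop:prescribe}
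There is a finite index $\Gam^\bullet \lhd \Gam$ with the following property. For each equivariant family of finite index subgroups $L_x < \Gam^\bullet_x$, $x \in \mc C$, there is a finite index $\Gam^\circ \lhd \Gam$ such that:
\begin{enumerate}
\item $\Gam^\circ_x = L_x$ for all $x$.
\item Let $H_w < \Gam^\circ_w$, $w \in \mc A$, be an equivariant family of finite index subgroups, with $H_w \cap \Gam_x = L_x \cap \Gam_w$ whenever $w$ passes through $x$. For every $\ell$ there is a finite index $\Gam' \lhd \Gam$ with $\Gam'_x = L_x$ and $\Gam'_w = H_w$ for all $x$ and $w$, such that $\Gam' \bs \mc T$ has girth greater than $\ell$.
\end{enumerate}
\end{prop}

\begin{pf}
Choose $\Gam^\bullet$ to miss the finite sets of Theorem \ref{thm:fill}(1), both for the cusp subgroups and for $\mc P$, and to meet the cusp subgroups inside the groups of Theorem \ref{thm:fill}(2). Let $\overline \Gam$ be the quotient of $\Gam$ by the normal subgroup generated by the $L_x$. It is hyperbolic and virtually compact special, and each $\Gam_x / L_x$ embeds in it.

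Let $N_T \lhd G_T$ be generated by the $L_x$ with $x \in T$. Then $N_T < \Gam^\bullet$, and $\overline \Gam$ is also the filling of $(\Gam, \mc P)$ along the $N_T$. So $\overline \Gam$ is hyperbolic relative to the groups $G_T / N_T$, and Theorem \ref{thm:fill}(3) applies to them. Take a finite index normal subgroup of $\overline \Gam$ that meets each $\Gam_x / L_x$ trivially and meets each $G_T / N_T$ inside the subgroup given by that theorem. Let $\Gam^\circ$ be its preimage.

Given the $H_w$, let $N \lhd G_T$ be generated by the $L_x$ and $H_w$ at the vertices of $T$. By the compatibility hypothesis, $G_T / N$ is the fundamental group of a finite graph of finite groups, with vertex groups $\Gam_x / L_x$ and $\Gam_w / H_w$ and Bass--Serre tree $N \bs T$. This group is residually finite and acts properly and cocompactly on the tree. So it has a finite index normal subgroup whose nontrivial elements move every vertex more than $\ell$.

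Intersect the preimage of that subgroup with $\Gam^\circ$ to get $G_T' \lhd G_T$. It contains $N$, its vertex stabilizers are the $L_x$ and $H_w$, and $G_T' \bs T$ has girth greater than $\ell$. Do this for each $G_T \in \mc P$. Theorem \ref{thm:fill}(3) then gives $\Gam' \lhd \Gam$ with $\Gam' \cap G_T = G_T'$.
\end{pf}


\section{Walls through every cusp}\label{sec:walls}

The goal of this section is the following theorem.

\begin{thm}\label{thm:walls}
Some finite index subgroup of $\Gam$ preserves a sparse family $\mc A \subset \mc W$ with $C(\mc A) = \mc C$.
\end{thm}

We will merge the orbits in $\mc W$ one at a time, discarding walls to remove crossings. The first lemma provides a height function with which to keep the chosen walls apart. Its proof is a simple case of the idea of trivial wall projections \cite{HW}, obtained from triple cosets as in \cite{Shepherd}.

\begin{lem}\label{lem:height}
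Let $\mc A, \mc B \subset \mc W$ be $\Gam$-invariant disjoint families. There are a finite index $\Gam' < \Gam$ and a homomorphism $\phi : \Gam' \to \Z$ that vanishes on $\Gam'_w$ for every $w \in \mc A \cup \mc B$, and is nonzero on $\Gam'_x$ for every $x \in C(\mc B) \smallsetminus C(\mc A)$.
\end{lem}

\begin{pf}
First fix one such $x$. Choose $\beta \in \mc B$ through $x$ and $\beta' \in \Gam_x \beta$ at $d_x$-distance at least $2$ from it. The walls of $\mc A$ are hemispheres of radius less than $1$, so none crosses both.

Consider the elements of $\Gam$ that carry some wall of $\mc A$ crossing $\beta$ to a wall crossing $\beta'$. By (W3) they form a finite union of sets $\Gam_{\beta'} g \Gam_\al \Gam_\beta$, and this union does not contain $1$. By Theorem \ref{thm:sep}, some finite index $\Gam_1 \lhd \Gam$ misses it and has $\beta' \notin \Gam_1 \beta$. In $\Gam_1 \bs \Hy^n$, the walls $\beta$ and $\beta'$ project to disjoint two-sided hypersurfaces $b$ and $b'$, and the image of each wall of $\mc A$ misses at least one of them.

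Recording crossings with $b$ and $b'$ gives a homomorphism from $\Gam_1$ to the free group on $b, b'$. It kills the stabilizers of walls in $\mc B$. It sends the stabilizer of a wall in $\mc A$ into a conjugate of $\langle b \rangle$ or $\langle b' \rangle$. By (W2), it sends some $t \in (\Gam_1)_x$ to a conjugate of a positive word containing both letters.

Pass to the quotient $\Z/s * \Z/s$, with $s$ larger than the length of this word. Now all wall stabilizers have finite image, while $t$ has infinite order. By M.~Hall's theorem, some free subgroup of finite index has a homomorphism to $\Z$ that is nonzero on a power of $t$. Its pullback is defined on a finite index subgroup of $\Gam$, vanishes on all the wall stabilizers in that subgroup, and is nonzero on the stabilizer of $x$.

Do this for one $x$ in each $\Gam$-orbit, and let $\Gam' \lhd \Gam$ have finite index and lie in all the resulting subgroups. The group of homomorphisms $\Gam' \to \Z$ vanishing on the wall stabilizers is invariant under conjugation by $\Gam$. So for every $x \in C(\mc B) \smallsetminus C(\mc A)$ it has a member that is nonzero on $\Gam'_x$. There are finitely many $\Gam'$-orbits of such $x$, so a generic member works for all of them.
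\end{pf}

Suppose that $\phi : \Gam \to \Z$ vanishes on the stabilizers of the walls in an invariant family. Then the family has a \emph{level function}, that is, an integer-valued function $\lambda$ with $\lambda(\gam w) = \lambda(w) + \phi(\gam)$. Write $\Gam[m] = \phi^{-1}(m\Z)$.

\begin{lem}\label{lem:levels}
Let $x_1, \dots, x_r$ be cusp points with $\phi(\Gam_{x_j}) \neq 0$, each lying on a wall of the family, and let $D$ be a positive integer. There are an integer $m$ and walls $\beta_j$ of the family such that $\Gam x_j \subset C(\Gam[m] \beta_j)$ and the levels $\lambda(\beta_j)$ are pairwise more than $D$ apart modulo $m$.
\end{lem}

\begin{pf}
Take a prime $m > r(D+1)$ such that each $\Gam_{x_j}$ maps onto $\Z/m$. Then $\Gam x_j = \Gam[m] x_j$. Translating a wall through $x_j$ by $\Gam_{x_j}$, we can make its level congruent to $j(D+1)$.
\end{pf}

Call two walls of a disjoint family \emph{neighbors at $x$} if they are consecutive among the parallel walls of the family through $x$.

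\begin{lem}\label{lem:thin}
Let $\mc A \subset \mc W$ be a $\Gam$-invariant disjoint family. Some finite index $\Gam' < \Gam$ preserves a sparse subfamily $\mc A'$ with $C(\mc A') = C(\mc A)$, such that no two neighbors in $\mc A'$ lie in the same $\Gam'$-orbit.
\end{lem}

\begin{pf}
Call two distinct walls of $\mc A$ close if they pass through a common $x$ at $d_x$-distance less than $20$. By (W3) and Theorem \ref{thm:sep}, we can shrink $\Gam$ so that close walls are never in the same orbit. By Lemma \ref{lem:height} for the pair $(\emptyset, \mc A)$, we can shrink it further so that there is a level function on $\mc A$, with $\phi$ nonzero at each point of $C(\mc A)$.

Levels of close walls differ by at most some $D$. Apply Lemma \ref{lem:levels} to representatives for $\Gam \bs C(\mc A)$. Then $\mc A' = \bigcup_j \Gam[m] \beta_j$ contains no close pair, and $C(\mc A') = C(\mc A)$. There are finitely many orbits of pairs of neighbors in $\mc A'$, so one more use of Theorem \ref{thm:sep} gives the last condition.
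\end{pf}

The next lemma lets us add new walls to $\mc A$, and discard the walls they cross, without losing a cusp point.

\begin{lem}\label{lem:insert}
Let $\mc A$ be sparse, with no two neighbors in the same $\Gam$-orbit, and let $\beta \in \mc W$. There is a finite index $\Gam' < \Gam$ such that $\mc U = \Gam' \beta$ has the following properties.
\begin{enumerate}
\item Walls of $\mc U$ that cross the same $\al \in \mc A$ lie in the same $\Gam_\al$-orbit.
\item If two neighbors at $x$ in $\mc A$ are each crossed by a wall of $\mc U$, then some wall of $\mc U$ passes through $x$ and crosses both.
\end{enumerate}
\end{lem}

\begin{pf}
Put $H = \Gam_\beta$. Let $T_1, \dots, T_s$ represent the $H$-orbits of components of $\mc T$ that meet $S(\beta)$, and set
\[
G_i = G_{T_i}, \qquad S_i = S(\beta) \cap T_i, \qquad Q_i = H \cap G_i.
\]
Then $Q_i$ is infinite by (W4) and geometrically finite. It acts on the tree $S_i$ of Lemma \ref{lem:subtree} with finite quotient.

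Given a finite set $F \subset G_i \smallsetminus Q_i$, we claim that there is a finite index subgroup $G_i' < G_i$, containing $Q_i$ and missing $F$, such that:
\begin{itemize}
\item[(a)] $Q_i \bs S_i$ embeds in $G_i' \bs T_i$, with image $\overline S_i$, say;
\item[(b)] each vertex of $G_i' \bs T_i$ outside $\overline S_i$ is joined to $\overline S_i$ by at most one edge.
\end{itemize}
By Theorem \ref{thm:sep}, $Q_i$ is closed, as are its products with the vertex and edge stabilizers of $T_i$. This gives a finite index $G_i'' > Q_i$ that misses $F$ and satisfies (a). The cover of the finite graph $G_i'' \bs T_i$ associated with $\pi_1(\overline S_i)$ consists of $\overline S_i$ with trees attached. By M.~Hall's theorem, the union of $\overline S_i$ and its adjacent edges embeds in a finite intermediate cover. Let $G_i'$ be the preimage of the fundamental group of that cover under $G_i'' \to \pi_1(G_i'' \bs T_i)$. It contains $Q_i$, since $Q_i$ maps into $\pi_1(\overline S_i)$. This proves the claim. Note that $G_i' \neq Q_i$, because a lattice in a wall crossing $\beta$ cannot preserve $\beta$.

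We choose the $G_i'$ in turn, using Theorem \ref{thm:rel}(2), so that $H_i = \langle H, G_1', \dots, G_i' \rangle$ is quasiconvex relative to $\mc P$ and is the amalgam of $H$ with the $G_j'$ over the $Q_j$, $j \leq i$. Every $\mc P$-parabolic subgroup of $H_i$ then fixes a vertex of the Bass--Serre tree. For the induction to continue we need $H_i \cap G_{i+1} = Q_{i+1}$. The group $Q_{i+1}$ fixes the vertex of $H$. By Lemma \ref{lem:peripheral} it fixes no edge there, since the stabilizers of those edges preserve components $h T_j$ with $h \in H$ and $j \leq i$. So the $\mc P$-parabolic group $H_i \cap G_{i+1}$, which contains $Q_{i+1}$, lies in $H$, as required.

Similarly, $G_i'$ fixes only its own vertex in the Bass--Serre tree of $H_s$. It follows that $H_s \cap G_i = G_i'$, and then that the $T_i$ lie in distinct $H_s$-orbits. Each nontrivial $H_s \cap G_T$ is conjugate to some $G_i'$ or to some $H \cap G_{T'}$, so $H_s$ is geometrically finite by Theorem \ref{thm:rel}(1).

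Each of the sets $G_i \smallsetminus G_i'$ and $\{ \gam \in \Gam : \gam T_i = T_j \}$, $j \neq i$, is a finite union of left cosets of $G_i'$ and misses $H_s$. By Theorem \ref{thm:sep}, some finite index $\Gam' > H_s$ also misses them. So $\Gam' \cap G_i = G_i'$, and the $T_i$ lie in distinct $\Gam'$-orbits.

Suppose that $\al \in T_i$ crosses $\gam \beta$, where $\gam \in \Gam'$. Then $\gam^{-1} \al \in h S_j$ for some $h \in H$ and some $j$, so $\gam h T_j = T_i$. Thus $j = i$, and $g = \gam h$ satisfies
\begin{equation}\label{eq:localize}
g \in G_i', \qquad g \beta = \gam \beta, \qquad g^{-1} \al \in S_i.
\end{equation}
For (1), translate by $\Gam'$ so that one of the two walls is $\beta$ and $\al \in S_i$. Write the other as $g \beta$ as in \eqref{eq:localize}. By (a), $g^{-1} \al = q \al$ for some $q \in Q_i$. Then $gq \in \Gam_\al$ takes $\beta$ to $g \beta$.

For (2), translate so that $x \in T_i$. By \eqref{eq:localize}, both neighbors map into $\overline S_i$, and by hypothesis their images are distinct. By (b), $x$ maps into $\overline S_i$. So $x \in g S_i$ for some $g \in G_i'$, and $g \beta$ is the required wall.
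\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:walls}]
By (W2), $\mc W$ is a finite union of $\Gam$-invariant disjoint families, and $C(\mc W) = \mc C$. By induction and Lemma \ref{lem:thin}, it suffices to prove the following. If $\mc A, \mc B \subset \mc W$ are invariant and disjoint, then some disjoint subfamily of $\mc A \cup \mc B$, invariant under a finite index subgroup, passes through every point of $C(\mc A) \cup C(\mc B)$.

Shrinking $\Gam$ and $\mc A$, we may assume by Lemma \ref{lem:thin} that $\mc A$ satisfies the hypotheses of Lemma \ref{lem:insert}. We may also assume that the homomorphism $\phi$ of Lemma \ref{lem:height} is defined on $\Gam$. Let $\lambda$ be a level function on $\mc A \cup \mc B$. By (W3) there is a $D$ that bounds the difference in level between any two crossing walls, and between any two neighbors in $\mc A$.

Apply Lemma \ref{lem:insert} to representatives for $\Gam \bs \mc B$, and call the $\Gam$-translates of the resulting families \emph{good}. They satisfy both conclusions of that lemma, they cover $\mc B$, and they are all invariant under one finite index $\Gam^\sharp \lhd \Gam$. Apply Lemma \ref{lem:levels} to $\Gam^\sharp$, the family $\mc B$, the constant $3D$, and representatives for the $\Gam^\sharp$-orbits in $C(\mc B) \smallsetminus C(\mc A)$. Let $\mc U_j$ be a good family containing $\beta_j$, and set
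\[
\mc B_j = \{ \beta \in \mc U_j : \lambda(\beta) \equiv \lambda(\beta_j) \bmod m \}, \qquad \mc B' = \bigcup_j \mc B_j.
\]
Let $\mc A'$ consist of the walls of $\mc A$ that cross no wall of $\mc B'$. Then $\mc A' \cup \mc B'$ is disjoint and $\Gam^\sharp[m]$-invariant, and it passes through every point of $C(\mc B) \smallsetminus C(\mc A)$.

Finally, let $x \in C(\mc A) \smallsetminus C(\mc A')$, and let $\al, \al' \in \mc A$ be neighbors at $x$. They are crossed by walls $\beta, \beta' \in \mc B'$, whose levels differ by at most $3D$. So $\beta$ and $\beta'$ lie in the same $\mc B_j$. By Lemma \ref{lem:insert}(2), a wall $\beta'' \in \mc U_j$ passes through $x$ and crosses $\al$. By Lemma \ref{lem:insert}(1), $\beta'' \in \Gam_\al \beta$, so $\lambda(\beta'') = \lambda(\beta)$. Thus $\beta'' \in \mc B_j$ and $x \in C(\mc B')$.
\end{pf}


\section{Regluing}\label{sec:reglue}

We now join all the cusps together. The statement allows us to keep the gluing maps inside a given group.

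\begin{thm}\label{thm:reglue}
Let $\G < \SO^+(q,\Q)$ contain an arithmetic lattice, and let $w_0$ be a wall through a cusp point $x_0$. Suppose that:
\begin{enumerate}
\item $\G$ is transitive on the pairs $(x,w)$ with $w \in \G w_0$ passing through $x \in \mc C$, and $\G x_0 = \mc C$;
\item some involution $\sigma \in \G$ fixes $x_0$, preserves $w_0$, and exchanges its two sides.
\end{enumerate}
Then for each $k \geq 1$, $\G$ contains a torsion-free lattice with exactly $k$ cusps, all with torus cross-sections.
\end{thm}

We need two elementary lemmas. A \emph{signed graph} is a finite graph, with loops and multiple edges allowed, whose edges are labeled $+$ or $-$. A cyclic order on the edge-ends at each vertex determines a \emph{ribbon surface}. It has an oriented disk for each vertex and a band for each edge, and the band respects the orientations of the disks exactly when its sign is $+$. The proof of the first lemma follows Xuong \cite{Xuong}.

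\begin{lem}\label{lem:ribbon}
Let $\mc G_0$ be a connected signed graph containing two edges with the same endpoints and opposite signs. Let $\mc G$ be obtained by taking two copies of each edge. Then some ribbon surface for $\mc G$ has connected boundary.
\end{lem}

\begin{pf}
Take a spanning tree in the first copy of $\mc G_0$. One of the two given edges closes a cycle of negative sign with it. The tree gives a disk, and the tree with this edge gives a M\"obius band. Start with whichever leaves an even number of edges of $\mc G$ unused. The unused edges form a connected graph, since they include the second copy of $\mc G_0$. A connected graph with an even number of edges can be oriented with all in-degrees even. So the unused edges split into pairs $\{e,f\}$ that share a vertex $c$.

We add one pair at a time, keeping the boundary connected. Attach $e$ anywhere. Attach the far end of $f$ anywhere, and put its end at $c$ on one of the two boundary arcs next to the end of $e$ at $c$, chosen as follows.

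If $e$ split the boundary into two circles, then the two arcs lie on different circles. Choose the arc that makes $f$ join those circles. If $e$ left the boundary connected, then the boundary now runs along the two arcs in opposite directions relative to the disk at $c$. So one choice makes $f$ twisted relative to an orientation of the boundary, and such a band leaves the boundary connected.
\end{pf}

\begin{lem}\label{lem:dense}
Given $N$ and $\epsilon > 0$, there is a finite set $\mc F \subset \Z^N \smallsetminus \{0\}$ such that a finite subgroup of $(\R/\Z)^N$ is $\epsilon$-dense if no character in $\mc F$ is trivial on it.
\end{lem}

\begin{pf}
Take a real trigonometric polynomial that has positive integral and is nonpositive outside the open $\epsilon$-ball at $0$. Let $\mc F$ be its set of nonzero frequencies. Its average over any coset of the subgroup equals its integral, so every coset meets the ball.
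\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:reglue}]
In \S\ref{subsec:walls}, choose $\Delta < \G$ and $\mc W \subset \G w_0$. By Theorem \ref{thm:walls} there are $\Gam_0 < \G$ and a $\Gam_0$-invariant sparse family $\mc A_0$ with $C(\mc A_0) = \mc C$. Let $\mc T_0$ be its incidence graph. Shrinking $\Gam_0$, we assume that it has $h \geq 2$ cusps. Every $\Gam_0$-orbit of components of $\mc T_0$ is infinite by Lemma \ref{lem:peripheral}. So we can choose representatives $x_1, \dots, x_h$ for $\Gam_0 \bs \mc C$ in distinct components. Choose $w_i \in \mc A_0$ through $x_i$, and $g_i \in \G$ taking $(x_0, w_0)$ to $(x_i, w_i)$.

\medskip
\noindent\textbf{Frames.} Let $U$ be the group of all translations fixing $x_0$. Fix a $\sigma$-invariant lattice $\Lam$ of rational translations in $U$, a horoball at $x_0$, and a coorientation of $w_0$. An \emph{oriented frame} at $x$ is a coset $gU$, with $g \in \G$ and $g x_0 = x$. The underlying \emph{frame} is $gU\langle \sigma \rangle$.

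A frame determines a lattice $g \Lam g^{-1}$, a horoball at $x$, and a parallel class of hyperplanes through $x$, namely that of $g w_0$. Its two orientations $gU$ and $g \sigma U$ give opposite coorientations of these hyperplanes. The \emph{standard} oriented frame at $\gam x_i$, $\gam \in \Gam_0$, is $\gam g_i U$. It is well defined by (W1). Write $F_0(x)$ for the underlying frame at $x$.

Put $u_i = g_1 \sigma g_i^{-1}$ for $1 \leq i \leq h$. Then $u_i$ takes $(x_i, w_i)$ to $(x_1, w_1)$. It takes the standard frame at $x_i$ to the one at $x_1$, reversing its orientation.

\medskip
\noindent\textbf{Ordinary and special walls.} By Theorem \ref{thm:sep} there is a finite index $\Gam_* \lhd \Gam_0$ such that:
\begin{itemize}
\item $u_i \Gam_* u_i^{-1} < \Gam_0$ for all $i$;
\item $(\Gam_*)_x < 2 (\Gam_0)_x$ for all $x$;
\item the $x_i$ map to distinct components of $\Gam_* \bs \mc T_0$.
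\end{itemize}
Apply Proposition \ref{prop:prescribe} to $(\Gam_0, \mc A_0)$ with $L_x = (\Gam^\bullet \cap \Gam_*)_x$, $H_w = (\Gam^\circ \cap \Gam_*)_w$, and $\ell = 6$. Set $\Gam_1 = \Gam' \cap \Gam_*$. It has the same vertex stabilizers as $\Gam'$, so $\Gam_1 \bs \mc T_0$ covers $\Gam' \bs \mc T_0$ and has girth greater than $6$.

Call the walls in the orbits $\Gam_1 w_i$ \emph{special}. A cusp point is \emph{exceptional} if, for some $i$, it lies on a wall of $\Gam_1 w_i$ but not in $\Gam_1 x_i$. A wall of $\mc A_0$ is \emph{ordinary} if it is not special and passes through no exceptional point. We claim:
\begin{itemize}
\item[$(**)$] every nonexceptional $y \in \Gam_0 x_i$ lies on an ordinary wall $w$ with $(y,w) \in \Gam_0 (x_i, w_i)$.
\end{itemize}
Since $(\Gam_1)_y < 2(\Gam_0)_y$, the pairs $(y,w) \in \Gam_0(x_i,w_i)$ give at least two edges at the image of $y$ in $\Gam_1 \bs \mc T_0$. Each component of that graph contains at most one special wall. An edge from $y$ to a wall that is not ordinary begins an embedded path of length $1$ or $3$ from $y$ to this special wall. Two such edges would give a cycle of length at most $6$. This proves $(**)$.

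Let $\mc A_1$ be the family of ordinary and special walls. It is sparse and $\Gam_1$-invariant, and $C(\mc A_1) = \mc C$. Set $u_w = 1$ if $w$ is ordinary and $u_w = u_i$ if $w \in \Gam_1 w_i$. In both cases $u_w w \in \mc A_0$. Define new frames by
\begin{equation}\label{eq:frames}
F(y) = u_w^{-1} F_0(u_w y) \qquad \text{for $w \in \mc A_1$ passing through $y$.}
\end{equation}
This does not depend on $w$. All walls of $\mc A_1$ through an exceptional point lie in one orbit $\Gam_1 w_i$. At other points \eqref{eq:frames} equals $F_0(y)$, by the choice of $u_i$ and because $u_i \Gam_1 u_i^{-1} < \Gam_0$. The same inclusion shows that $F$ is $\Gam_1$-equivariant. The parallel class of $F(y)$ is that of the walls of $\mc A_1$ through $y$.

A \emph{matching} from $w \in \mc A_1$ to $w' \in \mc A_1$ is an element $v \in u_{w'}^{-1} \Gam_0 u_w$ with $v w = w'$. Matchings are closed under composition and inverses, and they include the elements of $\Gam_1$. By \eqref{eq:frames}, $v F(y) = F(vy)$ for every cusp point $y$ of $w$. The matchings from $w$ to itself form a group containing $(\Gam_1)_w$ with finite index. So there are finitely many matchings onto a given wall, up to right multiplication by $\Gam_1$.

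\medskip
\noindent\textbf{Making matched walls isometric.} Apply Proposition \ref{prop:prescribe} again, now to $(\Gam_1, \mc A_1)$. Let $L_y$ be $N$ times the lattice of the frame $F(y)$, where the integer $N$ is chosen so that $L_y < \Gam^\bullet_y \cap 2 (\Gam_1)_y$ for all $y$. With the resulting $\Gam^\circ$, put
\[
H_w = \bigcap_{v} v\, \Gam^\circ_{w'}\, v^{-1},
\]
where $v$ runs over all matchings from walls $w' \in \mc A_1$ to $w$. Only finitely many distinct groups occur, so $H_w$ has finite index in $\Gam^\circ_w$. Every matching from $w$ to $w'$ conjugates $H_w$ to $H_{w'}$; in particular, the family is equivariant.

Matchings preserve frames. So for each cusp point $y$ of $w$, the stabilizer of $y$ in every group $v \Gam^\circ_{w'} v^{-1}$ is the stabilizer of $w$ in $L_y$. This is the compatibility condition of the proposition. Taking $\ell = 4$, we obtain $\Gam_2 \lhd \Gam_1$ with stabilizers $L_y$ and $H_w$.

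Let $M = \Gam_2 \bs \Hy^n$. The walls of $\mc A_1$ project to disjoint two-sided hypersurfaces $\Sigma_1, \dots, \Sigma_r$, and each matching induces an isometry between two of them. By the girth bound and the inclusion $L_y < 2 (\Gam_1)_y$:
\begin{itemize}
\item[(a)] each $\Sigma_j$ has at most one end in each cusp of $M$;
\item[(b)] each cusp meets at least two of the $\Sigma_j$, and two distinct cusps meet at most one $\Sigma_j$ in common.
\end{itemize}
Orient the frames $F(y)$ in a $\Gam_2$-equivariant way, using the standard orientation when $y$ is not exceptional. The cross-section of a cusp $c$ then fibers over an oriented circle $S_c$, with fibers parallel to the walls. Each $\Sigma_j$ that meets $c$ marks one point of $S_c$.

\medskip
\noindent\textbf{The signed graph.} Let $\mc G_0$ have the cusps of $M$ as vertices. Modulo $\Gam_2$ on both sides there are finitely many matchings. For each one, say $v$ from $w$ to $w'$, add a \emph{batch} of edges, one for each $H_w$-orbit of cusp points $y$ of $w$. This edge joins the cusp of $y$ to the cusp of $vy$. Its sign is $+$ exactly when $v$ preserves the orientation of the frame at $y$.

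By $(**)$, any two nonexceptional points of $\Gam_0 x_i$ give vertices joined by a positive edge. Also by $(**)$, there is an ordinary wall $\gam w_1$ with $\gam \in \Gam_0$. Then $\gam u_i$ is a matching from $w_i$ to $\gam w_1$. It joins every cusp on $w_i$ to a nonexceptional cusp, and it joins $x_i$ to $\gam x_1$ by a negative edge. Hence $\mc G_0$ is connected. The vertices given by $x_1$ and $\gam x_1$ are joined by edges of both signs.

Let $\mc G$ contain two copies of each batch. By Lemma \ref{lem:ribbon}, we can fix cyclic orders at its vertices that give a ribbon surface with connected boundary.

\medskip
\noindent\textbf{Realizing the cyclic orders.} For each cusp $c$, choose disjoint closed arcs in $\R/\Z$, one for each edge-end of $\mc G$ at $c$, in the given cyclic order. Take them all of the same length $2 \epsilon$. Let $\mc F$ be given by Lemma \ref{lem:dense} for $\epsilon$ and the torus $\prod_c \R/\Z$.

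Coorient the $\Sigma_j$. For $t \in \Z^r$, let $\phi_t : \Gam_2 \to \Z$ be intersection with $\sum t_j \Sigma_j$. It vanishes on every $H_w$. Its value on a loop going once around $S_c$ is a linear form $a_c(t) = \sum \pm t_j$, the sum being over the $\Sigma_j$ that meet $c$. By (b), these forms are nonzero and pairwise nonproportional. Hence the rational functions $\sum_c \kappa_c / a_c(t)$, $\kappa \in \mc F$, are nonzero. Fix $t$ at which they and all the $a_c$ are nonzero. Then fix a prime $m$ dividing no numerator or denominator of these values.

Let $\widetilde M \to M$ be the $m$-fold cyclic cover defined by $\phi_t$. Each $\Sigma_j$ has $m$ isometric lifts. Each cusp $c$ has connected preimage, whose base circle we identify with $\R/\Z$. A generator of the deck group rotates this circle by $\overline a_c / m$, where $\overline a_c$ is the inverse of $a_c(t)$ modulo $m$. By the choice of $m$, no character in $\mc F$ kills the vector $(\overline a_c / m)_c$. Its multiples are therefore $\epsilon$-dense.

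Consider a batch of $\mc G$, coming from a matching from $\Sigma_j$ to $\Sigma_{j'}$. By (a) and density, there is a lift $\Sigma$ of $\Sigma_j$ whose marked points lie in the arcs assigned to the initial ends of the batch. Likewise there is a lift $\Sigma'$ of $\Sigma_{j'}$ for the terminal ends. The lifts chosen in this way are all distinct, because the arcs are disjoint.

\medskip
\noindent\textbf{The new manifold.} Cut $\widetilde M$ along all the chosen lifts. For each batch, the matching identifies a neighborhood of $\Sigma$ with a neighborhood of $\Sigma'$. Use it to glue each side of $\Sigma$ to the side of $\Sigma'$ that corresponds to the opposite side of $\Sigma$. The result is a finite volume hyperbolic manifold $M'$ whose transition maps lie in $\G$.

Shrink the horoball at $x_0$ until the horoballs of the frames $F(y)$ lie in the $B_y$. The cusp neighborhoods they define in $\widetilde M$ are cut into slabs, one for each arc between consecutive cuts on the base circles. Matchings preserve frames, so the slabs are glued horosphere to horosphere. They therefore assemble into cusp neighborhoods over closed flat manifolds, with compact complement. Thus $M'$ is complete.

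At a positive edge, the slab arriving at one end is joined to the slab leaving the other end, and vice versa. At a negative edge, the two arriving slabs are joined, as are the two leaving slabs. This is how the arcs of the vertex disks are joined along the boundary of the ribbon surface. Hence $M'$ has exactly one cusp. Every component of $M'$ contains a slab, so $M'$ is connected, and $M' = \Gam \bs \Hy^n$ for a torsion-free lattice $\Gam < \G$.

The holonomy of the cusp preserves a frame, so it is conjugate into $U \langle \sigma \rangle$. The slabs form a bundle over a circle, so the holonomy also preserves a coorientation of the fibers. It is therefore conjugate into $U$, and the cross-section is a torus.

It remains to obtain $k$ cusps. Let $X$ be the graph dual to $\bigcup \Sigma_j$ in $M$. The manifold $M$ has at least two cusps and the forms $a_c$ are pairwise nonproportional, so $b_1(X) \geq 2$. Regluing does not change the number of pieces or of hypersurfaces. So the graph $X'$ dual to the lifts of all the $\Sigma_j$ in $M'$ has $\chi(X') = m \chi(X) < 0$, and $b_1(X') \geq 2$. The cusp group has cyclic image in $H_1(X')$, so some epimorphism $\Gam \to \Z$ kills it. The associated $k$-fold cyclic cover of $M'$ has exactly $k$ cusps, all tori.
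\end{pf}


\section{One-cusped hyperbolic manifolds}\label{sec:onecusp}

We apply Theorem \ref{thm:reglue} first to the full rational group and then to some integral ones. Let $r_v$ denote the reflection in $v^\perp$.

\begin{pf}[Proof of Theorem \ref{thm:main}]
Take $\G = \SO^+(q,\Q)$ and an isotropic line $x_0$ orthogonal to $W$. Choose nonzero orthogonal vectors $v_0, v_1 \in W$, and set $w_0 = v_0^\perp$ and $\sigma = r_{v_0} r_{v_1}$. Witt's theorem gives the required transitivity for $\Or(q,\Q)$. The elements $-1$ and $r_{v_0}$ both fix $(x_0, w_0)$, so it also holds for $\G$. Now apply Theorem \ref{thm:reglue}.
\end{pf}

\begin{pf}[Proof of Corollary \ref{cor:main}]
Lattices are Zariski dense. By the remark at the start of \S\ref{sec:arithmetic}, lattices in $\SO^+(q,\Q)$ and $\SO^+(q',\Q)$ can be commensurable only if $q$ and $q'$ are similar over $\Q$. There are infinitely many similarity classes of signature $(n,1)$. They are distinguished by the discriminant when $n$ is odd, and by the even Clifford algebra when $n$ is even.
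\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:arith}]
Clearly (2) implies (1), and (1) implies (3) by Corollary \ref{cor:twelve}. For $n = 2, 3$, the modular once-punctured torus and the figure-eight knot complement give (2). For $n = 4, \dots, 11$, let $K$ be the corresponding root lattice in the list
\[
A_3, \quad D_4, \quad D_5, \quad E_6, \quad E_7, \quad E_8, \quad E_8 \oplus A_1, \quad E_8 \oplus A_2.
\]
Each is alone in its genus (see the classification in \cite{LK}). In each, no vector of $K^* \smallsetminus K$ has even integral norm. Let $\mc L$ be the sum of $K$ and an even unimodular hyperbolic plane, and let $e$ be a primitive isotropic vector in that plane. Put $x_0 = \Q e$ and $\G = \Or(\mc L) \cap \SO^+(q,\Q)$.

If $e' \in \mc L$ is primitive and isotropic with $(e', \mc L) = a\Z$, then $e'/a \in \mc L^*$ has norm zero, so $a = 1$. Thus $e'$ lies in a unimodular hyperbolic plane. The complement of that plane is in the genus of $K$, hence is isometric to $K$. So $\Or(\mc L)$ is transitive on $\mc C$.

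In the first six cases let $v_0$ be a root of $K$, and put $a = 1$. For $E_8 \oplus A_1$, let $v_0$ be a root of $A_1$, and put $a = 2$. For $E_8 \oplus A_2$, let $v_0 \in A_2$ have norm $6$, and put $a = 3$. In each case $(v_0, \mc L) = a \Z$, and $r_{v_0}$ preserves $\mc L$. Set $w_0 = v_0^\perp$.

A vector in $\Or(\mc L) v_0$ orthogonal to $e$ has the form $v + te$. Here $t \in a\Z$, and $v \in K$ has the same norm as $v_0$ and satisfies $(v,K) \subset a\Z$. In the three cases, $v$ is a root of $K$, a root of $A_1$, or three times a minimal vector of $A_2^*$. So $\Or(K)$ is transitive on the possible $v$, and $(v,K) = a\Z$. Translation by $\mu \in K$ fixes $e$ and changes $t$ by $-(v, \mu)$. Hence $\Or(\mc L)$ is transitive on the pairs in Theorem \ref{thm:reglue}(1). Using $-1$ and $r_{v_0}$ as before, so is $\G$.

Finally, $K$ has a root $v_1$ orthogonal to $v_0$, and we take $\sigma = r_{v_0} r_{v_1}$. Theorem \ref{thm:reglue} gives a one-cusped torsion-free lattice in the arithmetic group $\G$. It has finite index in $\G$, so it is arithmetic.
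\end{pf}

The same proof gives arithmetic manifolds with any prescribed positive number of cusps for $4 \leq n \leq 11$. For $n \geq 12$, the one-cusped manifolds of Theorem \ref{thm:main} are never arithmetic.

The arXiv version of \cite{Stover} ends by arguing that hybrid constructions cannot give one cusp in high dimensions, since the cutting hypersurface already has many. That argument requires distinct cusps of the hypersurface to remain in distinct cusps after gluing. In $M'$ they all lie in the same one.

Our results concern real hyperbolic space only. The construction needs totally geodesic hypersurfaces, which the other rank one symmetric spaces lack, and we do not know whether one-cusped complex hyperbolic manifolds exist in every dimension. We also give no bound on the volumes of our examples.


\end{document}
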